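\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\D}{\rho\partial_\rho}

\title[Stability of shrinkers without symmetry]{Stability of shrinkers for the harmonic map heat flow without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study self-similar blowup for the heat flow of harmonic maps from $\R^d$. For every $d\geq3$ we exhibit a compact, $d$-dimensional, rotationally symmetric target and a shrinker that is asymptotically stable under all uniformly small perturbations, with no symmetry assumption. For $3\leq d\leq 6$ the target is the round sphere. We also prove that the explicit shrinkers of Glogi\'c, Kistner and Sch\"orkhuber are stable in the corotational class for all admissible parameters, and that for $d\geq7$ they are unstable outside this class. The proofs use no computer assistance.
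\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a closed connected Riemannian manifold. By \cite{MooSch80}, we may assume that $N$ is isometrically embedded in some $\R^m$ in such a way that its isometry group acts by orthogonal matrices. The negative gradient flow of the energy $\frac12\int|\nabla U|^2$ of maps $U:\R^d\to N$ is
\begin{equation}\label{HMHF}
\partial_tU=\Delta U+\mc A(U)(\nabla U,\nabla U),\qquad U(0,\cdot)=U_0,
\end{equation}
where $-\mc A$ is the second fundamental form of $N$. This flow was introduced by Eells and Sampson \cite{EelSam64}; see \cite{LinWan08} for the general theory. For Lipschitz data, \eqref{HMHF} has a unique solution whose gradient is bounded on compact time intervals. It is smooth for $t>0$ and can be continued as long as $\|\nabla U(t)\|_{L^\infty}$ stays bounded.

For $d\geq3$ solutions may become singular in finite time \cite{CorGhi89}, and self-similar solutions are among the basic singularity models \cite{Str88}. We call a non-constant smooth map $\Phi:\R^d\to N$ a \emph{shrinker} if $\Phi(x/\sqrt{T-t})$ solves the equation in \eqref{HMHF} and
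\begin{equation}\label{Decay}
|\nabla^k\Phi(y)|\lesssim\jb{y}^{-1},\qquad k=1,2,3.
\end{equation}

Our examples have rotationally symmetric targets. These carry a metric $du^2+g(u)^2d\Omega^2$, $(u,\Omega)\in(0,a^*)\times\Sp^{d-1}$, which closes up smoothly at both poles. In particular, $g$ is smooth and odd, with $g'(0)=1$. We put
\[
f:=gg',\qquad G:=g^2,
\]
and let $r_g$ be the least positive zero of $g'$. A map is \emph{corotational} if in polar coordinates it has the form $\rho\omega\mapsto(u(\rho),\omega)$. We use a dot for the derivative $\D$, and we set
\[
h:=\dot u,\qquad w:=\rho^{d-2}e^{-\rho^2/4}.
\]
For a corotational map the shrinker equation then reads
\begin{equation}\label{ODE}
\D(wh)=(d-1)\,w\,f(u).
\end{equation}
A corotational shrinker is \emph{monotone} if $u$ is smooth and odd, $u(0)=0$, $u'>0$ and $u<a^*$.

\subsection{Main results}

We measure perturbations $\eta:\R^d\to\R^m$ by
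\[
\|\eta\|_Y:=|\eta(0)|+\sup_{|x-x'|\leq1}|\eta(x)-\eta(x')|.
\]
This norm is dominated both by $3\|\eta\|_{L^\infty}$ and by $|\eta(0)|+\|\nabla\eta\|_{L^\infty}$.

\begin{definition}\label{Def:Stable}
A shrinker $\Phi$ is \emph{stable} if there are $\delta_0,\mu,C>0$ with the following property. For every Lipschitz map $U_0:\R^d\to N$ with $\delta:=\|U_0-\Phi\|_Y\leq\delta_0$ there exist $T>0$, $x_0\in\R^d$ and an isometry $R$ of $N$, with
\[
|T-1|+|x_0|+|R-I|\leq C\delta,
\]
such that the solution to \eqref{HMHF} exists on $[0,T)$ and has the form
\[
U(t,x)=R\,\Phi\Big(\frac{x-x_0}{\sqrt{T-t}}\Big)+\eta\Big(t,\frac{x-x_0}{\sqrt{T-t}}\Big),
\]
where
\begin{align}
|\eta(t,0)|+\|\nabla\eta(t,\cdot)\|_{L^\infty}&\leq C\delta\,(T-t)^\mu, && T/2\leq t<T,\label{Conv}\\
\|\eta(t,\cdot)\|_{L^\infty}&\leq C\|U_0-\Phi\|_{L^\infty}, && 0\leq t<T.\label{Sup}
\end{align}
A corotational shrinker is \emph{corotationally stable} if this holds for all corotational $U_0$, with $x_0=0$ and $R=I$.
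\end{definition}

No bound is imposed on the Lipschitz constant of $U_0$. For a monotone shrinker, \eqref{Conv} shows that $|\nabla U(t,x_0)|$ blows up at the rate $(T-t)^{-1/2}$.

\subsubsection{Stable shrinkers in all dimensions}

\begin{theorem}\label{Thm:Main}
For every $d\geq3$ there is a compact, $d$-dimensional, rotationally symmetric target that admits a stable shrinker. More precisely:
\begin{enumerate}
\item[(i)] For $3\leq d\leq6$, the round sphere $\Sp^d$ admits a monotone shrinker, and every monotone shrinker into $\Sp^d$ is stable.
\item[(ii)] For $d\geq7$ and any $\gamma>0$, there is such a target with $r_g=1$ that admits a stable monotone shrinker with $\sup u\leq1+\gamma$.
\end{enumerate}
\end{theorem}

The existence statement in (i) is due to Fan \cite{Fan99}. The round sphere cannot be used in (ii), since it has no corotational shrinkers for $d\geq7$ \cite{BizWas15}.

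\subsubsection{The explicit shrinkers}
Let $d\geq4$ and $0<\gamma<\sqrt2-1$, and put
\[
a=1+\gamma,\qquad \beta=\frac1{(d-1)a^4},\qquad b=2(1-a^{-2})\big((d-1)a^2-3\big).
\]
Glogi\'c, Kistner and Sch\"orkhuber \cite{GKS} constructed a compact target and a monotone shrinker $\Phi_{d,\gamma}$ with
\begin{equation}\label{Explicit}
g(u)^2=u^2-\frac{1+3\beta}{2}u^4+\beta u^6>0\quad(0<u\leq a),\qquad u(\rho)=\frac{a\rho}{\sqrt{\rho^2+b}}.
\end{equation}
Their main theorem is the stability of $\Phi_{d,\gamma}$ under corotational perturbations for $\gamma=\frac14$ and $d\in\{4,5,6,7\}$. We remove the restriction on the parameters and show that the symmetry assumption is essential.

\begin{theorem}\label{Thm:Explicit}
Let $d\geq4$ and $0<\gamma<\sqrt2-1$.
\begin{enumerate}
\item[(i)] The shrinker $\Phi_{d,\gamma}$ is corotationally stable.
\item[(ii)] If $d\geq7$ or $\gamma=\frac14$, then $\Phi_{d,\gamma}$ is not stable. Its linearization has a positive eigenvalue with an eigenfunction that is not generated by a symmetry.
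\end{enumerate}
\end{theorem}

Both theorems rest on the following criterion. Spectral stability means that all modes with non-negative eigenvalue come from symmetries; see Definition \ref{Def:Spectral}.

\begin{theorem}\label{Thm:Criterion}
A shrinker into a closed manifold is stable if and only if it is spectrally stable. A monotone shrinker that is spectrally stable in the corotational class is corotationally stable.
\end{theorem}

\begin{remark}
The data in \cite{GKS,AKS} are $\Phi+\eta_0$ in normal coordinates, with $\eta_0$ corotational and small in $\dot H^s\cap\dot H^k$, where $s$ is slightly above $d/2$ and $k>d+2$. Then $\eta_0(0)=0$ and $\|\nabla\eta_0\|_{L^\infty}$ is small. The exponential map at the pole has bounded derivatives, so by \eqref{Decay} these data are $Y$-close to $\Phi$. The uniform bound \eqref{Sup} has no counterpart in those papers. Moreover, Proposition \ref{Prop:Corot} below extends the spectral statement \cite[Proposition 3.1]{GKS} to all $(d,\gamma)$. That statement is the reason given in \cite{GKS} for restricting the parameters.
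\end{remark}

\begin{remark}
If we multiply the profile $u$ by a cutoff at a large scale $M$, we obtain a map that is constant outside a ball and has $Y$-distance $O(1/M)$ from $\Phi$. Theorem \ref{Thm:Main} therefore gives, for each $d\geq3$, a non-empty set of smooth finite energy data, open with respect to the uniform topology, that lead to self-similar blowup.
\end{remark}

\begin{remark}
We do not decide whether $\Phi_{d,\gamma}$ is stable without symmetry when $d\in\{4,5,6\}$ and $\gamma\neq\frac14$.
\end{remark}

\subsection{Related results}
For $\Sp^d$ with $3\leq d\leq6$, Fan \cite{Fan99} found infinitely many corotational shrinkers; see also \cite{Gas02}. The numerics of Biernat and Bizo\'n \cite{BieBiz11} suggest that the ground state governs generic corotational blowup. Its corotational stability for $d=3$ was proved by Biernat and Donninger \cite{BieDon18} and by Biernat, Donninger and Sch\"orkhuber \cite{BieDonSch17}. Angerer, Kistner and Sch\"orkhuber \cite{AKS} recently treated $d=4,5,6$. In \cite{BieDon18,AKS} the profile, which is monotone, and its spectrum are obtained with computer assistance. Wittenstein \cite{Wit26} extended corotational stability to small perturbations of the round metric. For other targets the closest work is \cite{GKS}, where it is also remarked, without proof, that any fixed $d$ can be handled for sufficiently small $\gamma$. For type II blowup into $\Sp^d$, $d\geq7$, see \cite{BieSek19,GhoIbrNgu19}.

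All of these stability results assume corotational symmetry. To our knowledge, no shrinker for \eqref{HMHF} was previously known to be stable without it. The variational stability of general shrinkers was studied by Zhang \cite{Zha12} and by Boling, Kelleher and Streets \cite{BKS17}. For related equations without symmetry, Donninger and Moscatelli \cite{DonMos26} proved stability of self-similar blowup for wave maps, and Greilhuber and Wallauch \cite{GreWal26} proved mode stability of a Yang--Mills shrinker in five dimensions.

\subsection{Construction of the shrinkers}\label{Sec:Construction}
Here and in Section \ref{Sec:Spectral}, integrals written without a measure are taken with respect to $d\rho/\rho$, over $(0,\infty)$ unless limits are shown.

Let $u$ be a bounded solution to \eqref{ODE}. Then $wh$ has a limit at infinity, and this limit is zero because $u$ is bounded. Hence
\begin{equation}\label{Tail}
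wh=-(d-1)\int_\rho^\infty wf(u),
\end{equation}
and so $u'=O(\rho^{-3})$. The equation then gives $u''=O(\rho^{-2})$ and $u'''=O(\rho^{-1})$. Thus \eqref{Decay} holds automatically for the profiles considered below.

\subsubsection{The sphere}\label{Sec:ExistSphere}
For completeness we recall a shooting argument; cf.\ \cite{Fan99}. Let $g=\sin$ and $3\leq d\leq6$, and let $u_c$ be the regular solution to \eqref{ODE} with $u_c(0)=0$ and $u_c'(0)=c>0$. Let $I_1$ be the set of $c$ for which $u_c$ reaches $\pi$ while $u_c'>0$. Let $I_2$ be the set of $c$ for which $u_c'$ vanishes before $u_c$ reaches $\pi$. Since the constants $\pi/2$ and $\pi$ are solutions, uniqueness shows that both events are transversal. So $I_1$ and $I_2$ are open and disjoint.

As $c\to\infty$, $u_c(\cdot/c)$ converges locally to a solution of $\ddot v+(d-2)\dot v=(d-1)\sin v\cos v$. The quantity $\dot v^2-(d-1)\sin^2v$ decreases from $0$, so $v$ stays in $(0,\pi)$ and tends to $\pi/2$. This point is a focus, because $(d-2)^2<4(d-1)$. Hence $\dot v$ changes sign, and large $c$ belong to $I_2$.

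As $c\to0$, $u_c/c$ converges locally to the regular solution of $\D(w\dot v)=(d-1)wv$. Here $w\dot v$ is positive and increasing, so $v$ grows faster than any power. Therefore $\dot v>\sqrt{d-1}\,v$ at some $\rho_1>\sqrt{2(d-2)}$. For small $c$, the quantity $\dot u_c^2-(d-1)\sin^2u_c$ is then positive at $\rho_1$. Its dot derivative is $(\rho^2-2d+4)\dot u_c^2$, so it increases from there on, and $c\in I_1$.

By connectedness some $c$ lies in neither set, and this yields a monotone shrinker.

\subsubsection{Dimensions $d\geq7$}\label{Sec:ExistHigh}
The target will consist of a cap attached to an almost cylindrical part. We prescribe $f\circ u$ as a function of $\rho$ and recover $u$ and $g$ from it.

Fix a smooth even function $\zeta$ with $\zeta(0)=1$ that is strictly decreasing on $[0,1]$ and vanishes on $[1,\infty)$. Fix also a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For small $\epsilon>0$ put $r=\rho/\epsilon$ and
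\[
F(\rho):=r\zeta(r)-\alpha\chi(r),\qquad h:=\frac{d-1}{w}\int_0^\rho wF,\qquad u:=\int_0^\rho h,
\]
where $\alpha>0$ is determined by $\int wF=0$. With $m_\zeta:=\int_0^1r^{d-2}\zeta(r)\,dr$ we have $\alpha\simeq_d m_\zeta\epsilon^{d-2}$.

For $\rho\leq\epsilon$, the monotonicity of $\zeta$ and of $e^{-\rho^2/4}$ gives $r\zeta(r)\leq h\lesssim r$. For $\rho\geq\epsilon$ we have
\begin{equation}\label{hOuter}
0<h=\frac{(d-1)\alpha}{w}\int_\rho^\infty\chi w\lesssim_d\alpha\,(\rho^{2-d}+\rho^{-2}).
\end{equation}
Consequently, uniformly in $\epsilon$,
\begin{equation}\label{hBounds}
F\leq h\lesssim1\ \text{ on }(0,\infty),\qquad h\simeq\rho/\epsilon\ \text{ on }(0,2\epsilon].
\end{equation}
The function $u$ is smooth and odd, with $u'>0$, $u'(0)=1/\epsilon$ and a finite limit $u_\infty$. Define $f$ by $f(u(\rho))=F(\rho)$, and let $G(u):=2\int_0^uf(v)\,dv$. Then $f$ is smooth and odd, $f'(0)=1$, and \eqref{ODE} holds. Furthermore,
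\begin{equation}\label{fOuter}
f(u)=-\alpha,\quad f'(u)=0\qquad\text{for }\rho\geq2\epsilon.
\end{equation}
Since $\dot G=2Fh$, the function $G$ increases for $\rho<\epsilon$, up to a value $G_1\simeq1$. By \eqref{hOuter},
\begin{equation}\label{GOuter}
G=G_1+O(\alpha)\qquad\text{for }\rho\geq\epsilon.
\end{equation}
For small $\epsilon$, therefore, $g=\sqrt G$ is a warping function that is smooth and positive on $(0,u_\infty]$. We extend it beyond $u_\infty$ so as to obtain a compact manifold. Then $u$ defines a monotone shrinker $\Phi_\epsilon$.

Finally, $r_g=u(\epsilon)\geq\int_0^1\zeta\,dr$ by \eqref{hBounds}, while $u_\infty-r_g\lesssim_d m_\zeta$ by \eqref{hOuter}. If we replace $\zeta$ by a high power of itself, then $m_\zeta/\int_0^1\zeta\,dr$ becomes as small as we wish. So we may fix $\zeta$ such that
\begin{equation}\label{gamma}
u_\infty\leq(1+\gamma)r_g\qquad\text{for all small }\epsilon.
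\end{equation}

\subsection{Outline of the proofs}
For the sphere, we compare the second variation with the scalar operator whose potential is the energy density. This comparison is known from the index theory of harmonic maps into spheres; see Karpukhin \cite{Kar21}. For a monotone shrinker it bounds the Morse index by $d+1$, and the translations in space and time already produce $d+1$ negative directions.

For $\Phi_\epsilon$, we use the localization formula for Schr\"odinger operators \cite{CFKS} to treat the cap and the cylinder separately. For $\Phi_{d,\gamma}$, a quadratic polynomial serves as a supersolution in the corotational class, and two explicit test fields give the instability.

The nonlinear argument takes place in a H\"older space of maps with bounded gradient. As in \cite{BieDonSch17,GKS}, decay is transferred from a Gaussian $L^2$ space by splitting the potential into a local part and a small part. We adjust the symmetry parameters at discrete times, in the spirit of Allard and Almgren \cite{AllAlm81}.

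\subsection{Notation and conventions}
The relation $A\lesssim B$ means $A\leq CB$ for a constant $C$, and $A\simeq B$ means that both $A\lesssim B$ and $B\lesssim A$. Constants may depend on $d$, $N$ and $\Phi$. In Sections \ref{Sec:ExistHigh} and \ref{Sec:High} they depend only on $d$, $\zeta$ and $\chi$. We write $\jb y=(1+|y|^2)^{1/2}$, and $\|\cdot\|_{C^{1/2}}$ is the sum of the supremum norm and the H\"older seminorm of order $\frac12$ on $\R^d$. We extend $\mc A$ to a smooth, compactly supported field of symmetric bilinear maps on $\R^m$.

\section{Formulation of the problem}

\subsection{Similarity variables}
Let $\sigma=e^{-|y|^2/4}$ and $\Delta_\sigma=\Delta-\frac12y\cdot\nabla$. If $U$ solves \eqref{HMHF}, then $V(\tau,y)=U(1-e^{-\tau},e^{-\tau/2}y)$ solves
\begin{equation}\label{SimEq}
\partial_\tau V=\Delta_\sigma V+\mc A(V)(\nabla V,\nabla V),
\end{equation}
and shrinkers are static solutions of this equation. The difference $\eta=V-\Phi$ satisfies
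\begin{equation}\label{PertEq}
\partial_\tau\eta=\Delta_\sigma\eta+\mc F(\eta),\qquad \mc F(\eta):=\mc A(V)(\nabla V,\nabla V)-\mc A(\Phi)(\nabla\Phi,\nabla\Phi).
\end{equation}
The linear part of $\mc F$ is $\mc F_1\eta=D\mc A(\Phi)[\eta](\nabla\Phi,\nabla\Phi)+2\mc A(\Phi)(\nabla\Phi,\nabla\eta)$. By \eqref{Decay},
\begin{align}
|\mc F(\eta)|&\lesssim\jb y^{-2}|\eta|+\jb y^{-1}|\nabla\eta|+|\nabla\eta|^2,\label{F1}\\
|\mc F(\eta)-\mc F_1\eta|&\lesssim\jb y^{-2}|\eta|^2+|\nabla\eta|^2.\label{F2}
\end{align}

\subsection{Functional setup}
Let $P(y)$ be the orthogonal projection onto $T_{\Phi(y)}N$. Put
\[
\mc H=\{\xi\in L^2_\sigma(\R^d;\R^m):P\xi=\xi\},\qquad \mc H^1=\mc H\cap H^1_\sigma.
\]
On tangent fields, the linearization $L=P(\Delta_\sigma+\mc F_1)$ is the Jacobi operator of the weighted energy $\frac12\int|\nabla V|^2\sigma\,dy$. The quadratic form of $-L$ is the second variation
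\[
Q(\xi)=\int_{\R^d}\Big(|P\nabla\xi|^2-\sum_i\big\langle\mathrm{Rm}(\xi,\partial_i\Phi)\partial_i\Phi,\xi\big\rangle\Big)\sigma\,dy,\qquad\xi\in\mc H^1.
\]
Since $H^1_\sigma$ embeds compactly into $L^2_\sigma$, this form defines $L$ as a self-adjoint operator on $\mc H$ that is bounded above and has compact resolvent.

Let $\mathfrak k\subset\mathfrak{so}(m)$ be the Lie algebra of the isometry group of $N$. Differentiating the family $e^K\Phi((x-x_0)/\sqrt{T-t})$ in $T$, $x_0$ and $K\in\mathfrak k$ gives
\[
L(y\cdot\nabla\Phi)=y\cdot\nabla\Phi,\qquad L\partial_j\Phi=\tfrac12\partial_j\Phi,\qquad L(K\Phi)=0.
\]
We denote the span of all these fields by $\mc Z$, and the span of the first two kinds by $\mc Z_+$. For a monotone shrinker, $d\Phi$ is invertible at every point, so $\dim\mc Z_+=d+1$.

\begin{definition}\label{Def:Spectral}
A shrinker is \emph{spectrally stable} if every eigenfunction of $L$ with non-negative eigenvalue lies in $\mc Z$. A monotone shrinker is \emph{spectrally stable in the corotational class} if every such eigenfunction of the form $p(\rho)\partial_u$ is a multiple of $y\cdot\nabla\Phi=h\,\partial_u$.
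\end{definition}

For the nonlinear problem we use the norm
\[
\|\eta\|_X:=\|\eta\|_{L^2_\sigma}+\|\nabla\eta\|_{C^{1/2}}\simeq|\eta(0)|+\|\nabla\eta\|_{C^{1/2}}.
\]
Note that $|\eta(y)|\lesssim\jb y\|\eta\|_X$. The free semigroup is $S_0(\tau)\eta=(e^{(1-e^{-\tau})\Delta}\eta)(e^{-\tau/2}\,\cdot)$. It is a contraction on $L^2_\sigma$ and on $L^\infty$, and the usual heat kernel bounds give
\begin{equation}\label{Free}
\begin{split}
\|\nabla S_0(\tau)\eta\|_{C^{1/2}}&\leq e^{-\tau/2}\|\nabla\eta\|_{C^{1/2}},\\
\|\nabla S_0(\tau)\eta\|_{C^{1/2}}&\lesssim e^{-\tau/2}(1+\tau^{-3/4})\|\eta\|_{L^\infty}.
\end{split}
\end{equation}

\section{Self-adjoint spectral theory}\label{Sec:Spectral}

\subsection{The sphere}

\begin{proposition}\label{Prop:Sphere}
Every monotone shrinker into $\Sp^d$, $d\geq3$, is spectrally stable.
\end{proposition}

\begin{proof}
We have $\Phi=(\omega\sin u,\cos u)\in\R^{d+1}$. By the shrinker equation, all components of $\Phi$ lie in the kernel of the scalar operator
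\[
S=-\Delta_\sigma-|\nabla\Phi|^2\quad\text{on }L^2_\sigma(\R^d).
\]
This operator has compact resolvent and a radial potential, so we may decompose it by spherical harmonics of degree $\ell$.

For $\ell=1$, the zero mode $\sin u$ is positive and hence is the ground state. It follows that $S$ is positive in all degrees $\ell\geq2$. For $\ell=0$, the zero mode is $\cos u$. If $u\leq\pi/2$ everywhere, then \eqref{Tail} would give $h\leq0$. So $\cos u$ has exactly one zero, and by Sturm's oscillation theorem it is the second radial eigenfunction. We conclude that $S$ has exactly one negative eigenvalue, which is simple, and that $\ker S$ is spanned by the components of $\Phi$.

Now let $S$ act componentwise on $\R^{d+1}$-valued functions. Its negative spectral subspace $\mc E$ has dimension $d+1$. For $\xi\in\mc H^1$ we have $\langle\partial_i\xi,\Phi\rangle=-\langle\xi,\partial_i\Phi\rangle$, and therefore
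\[
Q(\xi)=\int_{\R^d}\big(|\nabla\xi|^2-|\nabla\Phi|^2|\xi|^2\big)\sigma\,dy.
\]
Thus $Q$ is the restriction of the form of $S$ to tangent fields. In particular, $Q(\xi)\geq0$ whenever $\xi\perp\mc E$. Since $Q$ is negative definite on $\mc Z_+$, the orthogonal projection $\mc Z_+\to\mc E$ is injective. Both spaces have dimension $d+1$, so it is bijective.

Suppose that $L\xi=\lambda\xi$ with $\lambda\geq0$, $\xi\neq0$ and $\xi\perp\mc Z_+$. Choose $Z\in\mc Z_+$ with $\xi+Z\perp\mc E$. Then
\[
0\leq Q(\xi+Z)=-\lambda\|\xi\|_{\mc H}^2+Q(Z)\leq0.
\]
Hence $\lambda=0$, $Z=0$ and $S\xi=0$. So $\xi=K\Phi$ for a constant matrix $K$. The quadratic form $\langle Kv,v\rangle$ vanishes on the image of $\Phi$, which contains an open subset of $\Sp^d$. Therefore $K$ is antisymmetric and $\xi\in\mc Z$.
\end{proof}

\subsection{Separation of variables}
Let $\Phi$ be a monotone shrinker with $\sup u<a^*$. From now on $f$, $f'$ and $G$ are evaluated at $u(\rho)$. Write $\xi=\phi\,\partial_u+v$, where $v(\rho,\cdot)$ is a vector field on $\Sp^{d-1}$. Expanding the weighted energy of $(u+s\phi,\exp_\omega(sv))$ to second order in $s$ gives
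\[
Q(\xi)=\int w\int_{\Sp^{d-1}}\Big[\dot\phi^2+|\nabla\phi|^2+(d-1)f'\phi^2+4f\phi\operatorname{div}v+G\big(|\dot v|^2+|\nabla v|^2-(d-2)|v|^2\big)\Big]d\omega,
\]
where $\nabla$ and $\operatorname{div}$ refer to $\Sp^{d-1}$. Both $Q$ and the norm of $\mc H$ split orthogonally into the following sectors.

First, let $\phi=0$ and $\operatorname{div}v=0$. Then $\int_{\Sp^{d-1}}(|\nabla v|^2-(d-2)|v|^2)\,d\omega$ equals twice the squared $L^2$ norm of the symmetric part of $\nabla v$. So $Q\geq0$ in this sector, with equality only if $v$ is a Killing field independent of $\rho$. These fields belong to $\mc Z$ and form a space of dimension $d(d-1)/2$.

Second, let $\phi=p(\rho)\mc Y$ and $v=q(\rho)\nabla\mc Y$, where $\mc Y$ is a normalized spherical harmonic of degree $\ell$. Put $\kappa=\ell(\ell+d-2)$. By Bochner's formula, $\int_{\Sp^{d-1}}|\nabla^2\mc Y|^2d\omega=\kappa^2-(d-2)\kappa$. Hence $\|\xi\|^2_{\mc H}=\int\rho^2(p^2+\kappa Gq^2)w$, and $Q$ becomes
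\begin{equation}\label{Ql}
Q_\ell(p,q)=Q_0(p)+\kappa\int\Big[p^2+G\dot q^2+(\kappa-2d+4)Gq^2-4fpq\Big]w,
\end{equation}
where $Q_0(p)=\int(\dot p^2+(d-1)f'p^2)w$. The translation modes have $\ell=1$ and $(p,q)=(h/\rho,1/\rho)$.

Since $d\geq3$, Hardy's inequality shows that all these terms are continuous on $\mc H^1$. Also, smooth fields with compact support in $\R^d\setminus\{0\}$ are dense in $\mc H^1$. It therefore suffices to prove the inequalities below for $p,q\in C_c^\infty(0,\infty)$, including those stated under a continuous linear constraint.

We repeatedly use the ground state identity
\begin{equation}\label{GS}
\int\varrho\,\dot\varphi^2=\int\varrho\,v^2\big(\D(\varphi/v)\big)^2-\int\frac{\D(\varrho\dot v)}{v}\,\varphi^2.
\end{equation}
It holds for smooth $\varrho>0$ and any smooth function $v$ without zeros on the support of $\varphi$. Differentiating \eqref{ODE} gives $\D(w\dot h)=((d-1)f'+\rho^2)wh$. So \eqref{GS} yields
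\begin{equation}\label{Q0}
Q_0(h\varphi)=\int(\dot\varphi^2-\rho^2\varphi^2)\,h^2w.
\end{equation}

\subsection{Dimensions $d\geq7$}\label{Sec:High}

\begin{proposition}\label{Prop:High}
Let $d\geq7$. For all sufficiently small $\epsilon$, the shrinker $\Phi_\epsilon$ is spectrally stable.
\end{proposition}

\begin{proof}
We show that $Q_\ell$ is positive definite for $\ell\geq2$, and that $Q_0$ and $Q_1$ are positive definite on subspaces of codimension one. Then $Q$ is positive definite on a subspace of codimension $1+d+d(d-1)/2$. This number is at most $\dim\mc Z$, and the claim follows from the min-max principle.

\emph{The case $\ell=0$.} Impose $p(2\epsilon)=0$, so that $Q_0$ splits into an inner and an outer part. On $(2\epsilon,\infty)$ it equals $\int\dot p^2w$, by \eqref{fOuter}. On $(0,2\epsilon)$ we have $h^2w\simeq\epsilon^{-2}\rho^d$, by \eqref{hBounds}. Hardy's inequality thus gives $\int\dot\varphi^2h^2w\gtrsim\int\varphi^2h^2w$ there. Since $\rho^2\leq4\epsilon^2$, positivity follows from \eqref{Q0}.

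For $\ell\geq1$ put $\|(p,q)\|_*^2=\int(p^2+\kappa Gq^2)w$. Note that $\kappa\geq d-1\geq6$. All estimates below are uniform in $\ell$.

\emph{The inner region.} Let $p$ and $q$ be supported in $\rho\leq\frac12$. By \eqref{Q0}, $Q_0(p)\geq-\frac14\int p^2w$. Applying \eqref{GS} with $\varrho=Gw$ and $v=\rho^{-3}$, and using $\dot G=2Fh$, we get
\[
\int G\dot q^2w\geq\int\Big[6Fh+3\big(d-5-\tfrac12\rho^2\big)G\Big]q^2w.
\]
We may therefore bound the integral in \eqref{Ql} from below by replacing its bracket with
\[
p^2-4Fpq+6Fhq^2+\big(2d-12-\tfrac38\big)Gq^2.
\]
Where $F\geq0$, the inequality $F\leq h$ gives $4Fpq\leq\frac23p^2+6Fhq^2$. Where $F<0$, we have $|F|\leq\alpha$, $h\lesssim1$ and $G\simeq1$, so the terms containing $F$ are $O(\alpha)(p^2+Gq^2)$. Since $d\geq7$, the whole expression is at least $\frac14p^2+Gq^2$ for small $\epsilon$. Hence
\begin{equation}\label{Inner}
Q_\ell(p,q)\geq\|(p,q)\|_*^2.
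\end{equation}

\emph{The outer region.} Let $p$ and $q$ be supported in $\rho\geq2\epsilon$. By \eqref{fOuter} and \eqref{GOuter}, we have $Q_0(p)\geq0$ and
\begin{equation}\label{OuterPre}
Q_\ell(p,q)\geq\kappa\int\Big[\tfrac12p^2+G\dot q^2+(\kappa-2d+4-C\alpha)Gq^2\Big]w.
\end{equation}
For $\ell\geq2$ we have $\kappa\geq2d$, and \eqref{Inner} holds again.

For $\ell=1$, consider the model form $M(q)=\int(\dot q^2-(d-3)q^2)w$. By \eqref{GS} with $\varrho=w$ and $v=\rho^{-1}$,
\[
M(q)=\int_0^\infty\Big(|(\rho q)'|^2-\tfrac12(\rho q)^2\Big)\rho^{d-3}e^{-\rho^2/4}\,d\rho.
\]
The radial eigenvalues of $-\Delta_\sigma$ on $\R^{d-2}$ are $0,1,2,\dots$. So the constraint $\int\rho qw=0$ implies $M(q)\geq\frac12\int\rho^2q^2w$. On the other hand, \eqref{GS} with $v=\rho^{-2}$ gives $M(q)\geq\int(d-5-\rho^2)q^2w$. Combining the two, we obtain
\[
3M(q)\geq(d-5)\int q^2w\geq2\int q^2w.
\]
In particular, $\int(\dot q^2+q^2)w\lesssim M(q)$. Together with \eqref{GOuter} and \eqref{OuterPre}, this gives, for small $\epsilon$,
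\begin{equation}\label{Outer}
Q_1(p,q)\geq\tfrac12\|(p,q)\|_*^2\qquad\text{if }\int\rho qw=0.
\end{equation}

\emph{Localization.} Choose smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $\rho\leq2\epsilon$, $\chi_1=0$ for $\rho\geq\frac12$, and $|\dot\chi_j|\lesssim|\log\epsilon|^{-1}$. Then
\[
Q_\ell(p,q)=\sum_{j=1}^2Q_\ell(\chi_jp,\chi_jq)-\int(\dot\chi_1^2+\dot\chi_2^2)(p^2+\kappa Gq^2)w.
\]
For small $\epsilon$, \eqref{Inner} and \eqref{Outer} give $Q_\ell(p,q)\geq\frac14\|(p,q)\|_*^2$. This holds without any constraint for $\ell\geq2$, and under the single constraint $\int\rho\chi_2qw=0$ for $\ell=1$.
\end{proof}

\subsection{The explicit shrinkers}
Multiplying the target metric by a constant changes neither the flow nor $L$. We use this to normalize $\sup u=1$ in \eqref{Explicit}. Put
\[
x=\frac{\rho^2}{\rho^2+b},\qquad z=1-x,\qquad n=d-1,\qquad A=\frac{b+2d+4}{4}=\frac{3}{2a^2}+\frac{na^2}{2}.
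\]
Then $u^2=x$, $\dot x=2xz$, $\rho^2z=bx$, and
\[
h^2=xz^2,\qquad nG=x\Gamma,\qquad \Gamma:=n-Ax+x^2,\qquad nf'=n-6Ax+15x^2.
\]
Since $1<a^2<2$, we have $0<b<2d-5$, and thus $2<A<d$.

\begin{proposition}\label{Prop:Corot}
For all $d\geq4$ and $0<\gamma<\sqrt2-1$, the shrinker $\Phi_{d,\gamma}$ is spectrally stable in the corotational class.
\end{proposition}

\begin{proof}
Let $\rho_0>0$ be the unique solution of $\rho_0^2+12x(\rho_0)=2d+4$. Put $\varrho=h^2w$ and $v=\rho^2-\rho_0^2$. Since $\dot\varrho/\varrho=d-6x-\rho^2/2$, we find
\[
-\frac{\D(\varrho\dot v)}{\varrho v}-\rho^2=12\rho^2\,\frac{x(\rho)-x(\rho_0)}{\rho^2-\rho_0^2}=\frac{12\,b\,x}{\rho_0^2+b}.
\]
We apply \eqref{Q0} and \eqref{GS} on each side of $\rho_0$. This gives
\[
Q_0(p)\geq\frac{12\,b}{\rho_0^2+b}\int x\,p^2w\qquad\text{whenever }p(\rho_0)=0.
\]
So $L$ has at most one non-negative eigenvalue in the corotational sector, counted with multiplicity. It is the eigenvalue $1$, with eigenfunction $h\,\partial_u$.
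\end{proof}

\begin{proposition}\label{Prop:Unstable}
If $d\geq7$ or $\gamma=\frac14$, then the linearization at $\Phi_{d,\gamma}$ has a positive eigenvalue with an eigenfunction orthogonal to $\mc Z$.
\end{proposition}

\begin{proof}
We work in a sector with $\ell=1$, with translation mode $\xi_1=(h/\rho,1/\rho)$. It suffices to find $\xi$ in this sector with
\begin{equation}\label{Test}
Q(\xi)+\frac{\langle\xi,\xi_1\rangle_{\mc H}^2}{2\|\xi_1\|_{\mc H}^2}<0.
\end{equation}
Indeed, the left side is the value of $Q$ on the component of $\xi$ orthogonal to $\mc Z_+$. Both test fields below are bounded and have gradient $O(1/\rho)$, so they belong to $\mc H^1$. We write $\E$ for the average with respect to $w\,d\rho/\rho$.

\emph{The case $d\geq7$.} Take $\xi=(1,0)$. The identity $\int\D(wz)=0$ reads
\begin{equation}\label{Moment}
b\,\E x=2(d-2)\E z-4\E(xz)=2(d-4)\E z+4\E z^2.
\end{equation}
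Hence
\[
\frac{Q(\xi)}{\int w}=\E(2n-6Ax+15x^2)=7-d-12\,\E z+9\,\E z^2.
\]
Next, $(\rho h)^2=bx\cdot xz$. Also $A<d$ implies $\Gamma\geq z(n-x)\geq(d-2)z$. By the Cauchy--Schwarz inequality and \eqref{Moment},
\[
\frac{\langle\xi,\xi_1\rangle_{\mc H}^2}{2\|\xi_1\|_{\mc H}^2\int w}=\frac{(\E(\rho h))^2}{2\,\E(h^2+nG)}\leq\frac{b\,\E x\;\E(xz)}{2(d-2)\E(xz)}\leq\E z.
\]
Since $0<z<1$, we have $7-d-11\,\E z+9\,\E z^2<0$, which proves \eqref{Test}.

\emph{The case $\gamma=\frac14$, $d\in\{4,5,6\}$.} Take $\xi=(1,g'/g)$. For the round sphere this would be a Killing field. By \eqref{ODE},
\[
\langle\xi,\xi_1\rangle_{\mc H}=\int\rho(h+nf)w=\int\D(\rho wh)=0.
\]
Put $D=g'^2-gg''$, so that $f'=2g'^2-D$ and $\dot q=-h D/G$. Testing \eqref{ODE} with $g'/g$ gives $n\int g'^2w=\int h^2Dw/G$. Therefore
\[
Q(\xi)=n\int\Big[1-D+\frac{h^2D^2}{G}-ng'^2\Big]w=-n\int(D-1)\Big(1-\frac{h^2D}{G}\Big)w.
\]
With $J=2A^2-5n-3Ax+3x^2$ and $B=2n-A-(n-1)x$, a direct computation gives
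\[
D-1=\frac{x^2J}{n\Gamma},\qquad 1-\frac{h^2D}{G}=\frac{nxz^2B+x^2(B^2-z^2J)}{\Gamma^2}.
\]
The functions $J$ and $\Gamma$ decrease on $[0,1]$, and $B\geq(2n-A)z$ because $A<n+1$. The relevant values are the following.
\[
\begin{array}{c|cccc}
n & A & (2n-A)^2 & J(0) & J(1)\\ \hline
3 & 3.30375 & >7.2 & <6.9 & >-0.082\\
4 & 4.085 & >15.3 & <13.4 & >4\\
5 & 4.86625 & >26.3 & <22.4 & >10
\end{array}
\]
In all three cases $B^2\geq z^2J$, and so $1-h^2D/G\geq nxz^2B/\Gamma^2>0$. For $n=4,5$ we also have $D>1$, and $Q(\xi)<0$ follows.

For $n=3$ we have $b=1.215$, and the set $\{x\geq x_1\}$ has probability $\exp\big(-\frac{bx_1}{4(1-x_1)}\big)$. Let $\mc I=(D-1)(1-h^2D/G)$. Since $J(0.97)>0$, we have $\mc I\geq0$ for $x\leq0.97$. The set $\{x>0.97\}$ has probability less than $10^{-4}$, and on it $D-1>-0.04$, so $\mc I>-0.04$. The set $\{\frac12\leq x\leq\frac23\}$ has probability greater than $\frac16$. On it $J>\frac32$, $\Gamma<\frac85$ and $B>\frac43$, which gives $\mc I>0.006$. Thus $\E\,\mc I>0$ and $Q(\xi)<0$.
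\end{proof}

\section{The nonlinear time evolution}

In this section $\Phi$ is an arbitrary shrinker into a closed manifold $N$.

\subsection{Estimates for the initial data}
We first pass from $Y$ to $X$ by parabolic smoothing. For the general theory with rough data, see \cite{KocLam12,Wan11}. The version we need has a short direct proof.

\begin{lemma}\label{Lem:Smoothing}
There is $t_0\in(0,\frac14]$ with the following property. If $U_0$ is Lipschitz and $\delta=\|U_0-\Phi\|_Y$ is sufficiently small, then $U$ exists on $[0,t_0]$, and $\eta(t)=U(t)-\Phi(\cdot/\sqrt{1-t})$ satisfies
\[
\sup_{t\leq t_0}\|\eta(t)-\eta(0)\|_{L^\infty}\leq2\delta,\qquad\|\eta(t_0)\|_X\lesssim\delta.
\]
\end{lemma}

\begin{proof}
We may assume $\delta>0$. The function $\mc F=(\partial_t-\Delta)\eta$ obeys \eqref{F1}, with $x$ in place of $y$. Suppose that $\|\eta(t)-\eta(0)\|_{L^\infty}\leq3\delta$ on some interval $[0,t_1]$ with $t_1\leq t_0$. Then $|\eta|\lesssim\delta\jb x$, and hence
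\begin{equation}\label{F3}
|\mc F|\lesssim\delta+|\nabla\eta|+|\nabla\eta|^2.
\end{equation}
Fix $x_1\in\R^d$ and put $e=|\eta-\eta(0,x_1)|^2$. On the unit ball around $x_1$ we have $e\leq16\delta^2$, and $e\leq\delta^2$ at $t=0$. For small $\delta$,
\[
(\partial_t-\Delta)e\leq-2|\nabla\eta|^2+8\delta|\mc F|\lesssim\delta^2
\]
on this ball. The maximum principle gives $e\leq\delta^2(1+16|x-x_1|^2+Ct)$. Setting $x=x_1$ and taking $Ct_0\leq3$, we improve the bound $3\delta$ to $2\delta$. By continuity, the first estimate holds as long as the solution exists in $[0,t_0]$.

Now let $k(t)=\sup_{0<t'\leq t}\sqrt{t'}\,\|\nabla\eta(t')\|_{L^\infty}$. This function is continuous, and $k(0+)=0$ since $U_0$ is Lipschitz. For $t\leq1$ we have $\|\nabla^je^{t\Delta}\psi\|_{L^\infty}\lesssim t^{-j/2}\|\psi\|_Y$, $j=1,2$. Duhamel's formula on $[t'/2,t']$ and \eqref{F3} therefore give
\[
k(t)\lesssim\delta+\sqrt{t_0}\,k(t)+k(t)^2.
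\]
After decreasing $t_0$, we obtain $k\lesssim\delta$ by continuity. So the solution exists on $[0,t_0]$, and $\|\mc F\|_{L^\infty}\lesssim\delta$ on $[t_0/2,t_0]$. Duhamel's formula on this interval yields the bound in $X$.
\end{proof}

Next we describe the action of the symmetries. For $\theta=(s,a,K)\in\R\times\R^d\times\mathfrak k$ and $W:\R^d\to N$, put
\[
W^\theta(y)=e^{-K}W(a+e^sy),\qquad Z_\theta=s\,y\cdot\nabla\Phi+a\cdot\nabla\Phi-K\Phi.
\]
The linear map $\theta\mapsto Z_\theta$ is onto $\mc Z$. We denote by $\Pi_{\mc Z}$ the orthogonal projection of $L^2_\sigma(\R^d;\R^m)$ onto $\mc Z$.

\begin{lemma}\label{Lem:Sym}
For $|\theta|\leq1$ we have $\|\Phi^\theta-\Phi\|_{L^\infty}\lesssim|\theta|$ and
\begin{align}
\|W^\theta-\Phi\|_X&\lesssim|\theta|+\|W-\Phi\|_X,\label{Sym1}\\
\|W^\theta-W-Z_\theta\|_{L^2_\sigma}&\lesssim|\theta|\big(|\theta|+\|W-\Phi\|_X\big).\label{Sym2}
\end{align}
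In particular, if $\|W-\Phi\|_X\leq\delta$ and $\delta$ is small, then there is $\theta$ with
\begin{equation}\label{Modulate}
|\theta|\lesssim\delta,\qquad\|W^\theta-\Phi\|_X\lesssim\delta,\qquad\|\Pi_{\mc Z}(W^\theta-\Phi)\|_{L^2_\sigma}\lesssim\delta^2.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Decay}, the derivative of $\Phi^\theta$ with respect to $\theta$ is bounded in $C^2(\R^d)$. Taylor's formula gives $\Phi^\theta-\Phi=Z_\theta+O(|\theta|^2\jb y^2)$. For $\eta=W-\Phi$ we have $\|\eta^\theta\|_X\lesssim\|\eta\|_X$ and $|\eta^\theta-\eta|\lesssim|\theta|\jb y\|\eta\|_X$. This proves the first three estimates. For \eqref{Modulate}, take the $\theta$ of least norm with $Z_\theta=-\Pi_{\mc Z}\eta$.
\end{proof}

\subsection{The evolution on bounded time intervals}

\begin{proposition}\label{Prop:Step}
For every $\tau_*>0$ there are $\delta_*,C_*>0$ such that the following holds. Let $V(0):\R^d\to N$ satisfy $\|V(0)-\Phi\|_X\leq\delta\leq\delta_*$. Then the solution to \eqref{SimEq} exists on $[0,\tau_*]$, and on this interval $\eta=V-\Phi$ satisfies
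\begin{equation}\label{Step1}
\|\eta(\tau)\|_X\leq C_*\delta,\qquad\|\eta(\tau)-e^{\tau L}P\eta(0)\|_{L^2_\sigma}\leq C_*\delta^2.
\end{equation}
If, in addition, $\Phi$ is spectrally stable and $\|\Pi_{\mc Z}\eta(0)\|_{L^2_\sigma}\leq\delta^2$, then
\begin{equation}\label{Step2}
\|\eta(\tau)\|_X\leq C_1e^{-\mu_1\tau}\delta+C_*\delta^2,
\end{equation}
where $C_1,\mu_1>0$ do not depend on $\tau_*$.
\end{proposition}

\begin{proof}
The constant $C_*$ may increase from line to line. We start from Duhamel's formula
\begin{equation}\label{Duhamel}
\eta(\tau)=S_0(\tau)\eta(0)+\int_0^\tau S_0(\tau-\tau')\mc F(\eta(\tau'))\,d\tau'.
\end{equation}
As long as $\|\nabla\eta\|_{L^\infty}\leq1$, \eqref{F1} gives $\|\mc F(\eta)\|_{L^\infty}\lesssim\|\eta\|_X$. By \eqref{Free} and the singular Gronwall lemma, $\|\eta(\tau)\|_X\leq C_*\delta$. For small $\delta_*$, a continuity argument yields existence on $[0,\tau_*]$ and the first bound in \eqref{Step1}.

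Next, split $\eta=\xi+\nu$ with $\xi=P\eta$. Let $\pi_N:\R^m\to\R^m$ be a smooth, compactly supported map that agrees with the nearest point projection near $N$. Since $\Phi$ and $\Phi+\eta$ take values in $N$, and $D\pi_N(\Phi)=P$, Taylor's formula gives
\[
\nu=\int_0^1(1-s)\,D^2\pi_N(\Phi+s\eta)(\eta,\eta)\,ds.
\]
Hence $|\nu|+|\nabla\nu|\leq C_*\delta^2\jb y^2$. Applying $P$ to \eqref{PertEq}, we get
\[
\partial_\tau\xi=L\xi+\mc R,\qquad\mc R=P\Delta_\sigma\nu+P\mc F_1\nu+P\big(\mc F(\eta)-\mc F_1\eta\big).
\]
Because $P\nu=0$, we have $P\Delta_\sigma\nu=-2\sum_i\partial_iP\,\partial_i\nu-(\Delta_\sigma P)\nu$. The coefficients here are bounded, by \eqref{Decay}. Together with \eqref{F2}, this gives $\|\mc R\|_{L^2_\sigma}\leq C_*\delta^2$. The field $\xi$ is bounded in $\mc H^1$ and continuous in $\mc H$, so we may test its equation against the eigenfunctions of $L$. We obtain $\xi(\tau)=e^{\tau L}\xi(0)+\int_0^\tau e^{(\tau-\tau')L}\mc R(\tau')\,d\tau'$, and the second bound in \eqref{Step1} follows.

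Now assume spectral stability. Then $L\leq-\mu_1$ on $\mc H\cap\mc Z^\perp$ for some $\mu_1\in(0,\frac14]$. By \eqref{Step1} and the assumption on $\Pi_{\mc Z}\eta(0)$,
\[
\|\eta(\tau)\|_{L^2_\sigma}+\|\eta(\tau)\|_X^2\leq\Lambda(\tau):=e^{-\mu_1\tau}\delta+C_*\delta^2.
\]
Let $\varepsilon>0$. Outside a large ball, the linear terms in \eqref{F1} are bounded by a small multiple of $\|\eta\|_X$. Inside that ball, we interpolate the $C^1$ norm between $C^{1,1/2}$ and $L^2$. This gives
\[
\|\mc F(\eta)\|_{L^\infty}\leq\varepsilon\|\nabla\eta\|_{C^{1/2}}+C_\varepsilon\Lambda(\tau),
\]
with $C_\varepsilon$ independent of $\tau_*$. Since $\mu_1\leq\frac14$,
\[
\int_0^\tau e^{-(\tau-\tau')/2}\big(1+(\tau-\tau')^{-3/4}\big)\Lambda(\tau')\,d\tau'\lesssim\Lambda(\tau)
\]
with an absolute constant. By \eqref{Duhamel} and \eqref{Free}, the finite quantity $M=\sup_{\tau\leq\tau_*}\|\nabla\eta(\tau)\|_{C^{1/2}}/\Lambda(\tau)$ therefore satisfies
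\[
M\leq1+C(\varepsilon M+C_\varepsilon),
\]
where $C$ does not depend on $\tau_*$ or $\varepsilon$. Choosing $\varepsilon=1/(2C)$ proves \eqref{Step2}.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{Thm:Criterion}]
\emph{Sufficiency.} Let $\Phi$ be spectrally stable. By \eqref{Modulate} and \eqref{Step2}, we can fix first a large $\tau_*$ and then a small $\delta_1$ with the following property. If $\|W-\Phi\|_X\leq\delta'\leq\delta_1$, then there is $\theta$ with $|\theta|\lesssim\delta'$ such that the solution to \eqref{SimEq} with $V(0)=W^\theta$ satisfies
\begin{equation}\label{Contract}
\sup_{\tau\leq\tau_*}\|V(\tau)-\Phi\|_X\lesssim\delta',\qquad\|V(\tau_*)-\Phi\|_X\leq\tfrac12\delta'.
\end{equation}
From now on, constants may depend on $\tau_*$.

Let $\delta=\|U_0-\Phi\|_Y$ be small. We construct times $t_j$, centers $z_j$, scales $\lambda_j$ and isometries $R_j$ such that
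\[
W_j:=R_j^{-1}U(t_j,z_j+\lambda_j\,\cdot)\qquad\text{satisfies}\qquad\|W_j-\Phi\|_X\leq C_2\,2^{-j}\delta.
\]
For $j=0$ this follows from Lemma \ref{Lem:Smoothing}, with $z_0=0$, $\lambda_0=\sqrt{1-t_0}$ and $R_0=I$. Given $W_j$, take $\theta_j=(s_j,a_j,K_j)$ and $V_j$ as in \eqref{Contract}, and set
\begin{gather*}
z_{j+1}=z_j+\lambda_ja_j,\qquad R_{j+1}=R_je^{K_j},\qquad T_{j+1}=t_j+\lambda_j^2e^{2s_j},\\
\lambda_{j+1}=\lambda_je^{s_j-\tau_*/2},\qquad t_{j+1}=T_{j+1}-\lambda_{j+1}^2.
\end{gather*}
By uniqueness and the symmetries of \eqref{HMHF}, $U$ exists up to time $t_{j+1}$, and
\[
V_j(\tau,y)=R_{j+1}^{-1}U\big(t,z_{j+1}+\sqrt{T_{j+1}-t}\;y\big),\qquad T_{j+1}-t=(T_{j+1}-t_j)e^{-\tau}.
\]
Thus $W_{j+1}=V_j(\tau_*)$, and the induction continues.

Put $T_0=1$, so that $T_j=t_j+\lambda_j^2$ for all $j$. Since $|\theta_j|\lesssim2^{-j}\delta$, we have $\lambda_j^2\simeq e^{-j\tau_*}$. Moreover, $T_j$, $z_j$ and $R_j$ converge to limits $T$, $x_0$ and $R$, with
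\[
\lambda_j^{-2}|T-T_j|+\lambda_j^{-1}|x_0-z_j|+|R-R_j|\lesssim2^{-j}\delta.
\]
In particular, $t_j\to T$ and $|T-1|+|x_0|+|R-I|\lesssim\delta$. For $t\in[t_j,t_{j+1}]$ we have $T-t\simeq\lambda_j^2$, and
\[
R^{-1}U(t,x_0+\sqrt{T-t}\,\cdot)=V_j(\tau)^\theta\qquad\text{for some }|\theta|\lesssim2^{-j}\delta.
\]
By \eqref{Sym1} and \eqref{Contract}, with $\mu=\tau_*^{-1}\log2$,
\begin{equation}\label{Final}
\|R^{-1}U(t,x_0+\sqrt{T-t}\,\cdot)-\Phi\|_X\lesssim\delta\,(T-t)^\mu,\qquad t_0\leq t<T.
\end{equation}
This proves \eqref{Conv}.

Recall that $\delta\leq3\|U_0-\Phi\|_{L^\infty}$. For $t\leq t_0$, the bound \eqref{Sup} then follows from Lemmas \ref{Lem:Smoothing} and \ref{Lem:Sym}. For $t\geq t_0$, the difference in \eqref{Final} solves \eqref{PertEq} in the time $\tau=\log\frac{T-t_0}{T-t}$. By \eqref{F1} and \eqref{Final}, $\|\mc F\|_{L^\infty}\lesssim\delta e^{-\mu\tau}$. Since $S_0$ is a contraction on $L^\infty$, \eqref{Duhamel} gives \eqref{Sup}.

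\emph{The corotational case.} The flow preserves corotational symmetry, and $P\eta$ is then of the form $p(\rho)\partial_u$. We replace $\mc H$ by the subspace of such fields and $\mc Z$ by the span of $y\cdot\nabla\Phi$, and we use only parameters $\theta=(s,0,0)$. The argument above applies unchanged and gives $x_0=0$ and $R=I$.

\emph{Necessity.} Suppose that $\Phi$ is stable but not spectrally stable. Then there is $\psi\perp\mc Z$, $\psi\neq0$, with $L\psi=\lambda\psi$ and $\lambda\geq0$. Choose a smooth, compactly supported tangent field $\xi_0$ with $\langle\xi_0,\psi\rangle_{\mc H}=1$, and let $U_0=\pi_N(\Phi+\varepsilon\xi_0)$. Definition \ref{Def:Stable} provides $T$, $x_0$ and $R=e^K$ such that $\theta=(\frac12\log T,x_0,K)$ is $O(\varepsilon)$. The function
\[
V(\tau,y)=R^{-1}U\big(T-Te^{-\tau},x_0+\sqrt Te^{-\tau/2}y\big)
\]
solves \eqref{SimEq} with $V(0)=U_0^\theta$. By Lemma \ref{Lem:Sym}, \eqref{Step1} and $\psi\perp Z_\theta$, for each fixed $\tau\geq\log2$ we have
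\[
\langle V(\tau)-\Phi,\psi\rangle_{L^2_\sigma}=e^{\lambda\tau}\varepsilon+O_\tau(\varepsilon^2).
\]
By \eqref{Conv}, the left side is at most $Ce^{-\mu\tau}\varepsilon$, with $C$ independent of $\tau$ and $\varepsilon$. Letting first $\varepsilon\to0$ and then $\tau\to\infty$, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Part (i) follows from Section \ref{Sec:ExistSphere}, Proposition \ref{Prop:Sphere} and Theorem \ref{Thm:Criterion}. For part (ii), fix $\zeta$ such that \eqref{gamma} holds, and then choose $\epsilon$ as in Proposition \ref{Prop:High}. Rescale the target metric so that $r_g=1$, and apply Theorem \ref{Thm:Criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Explicit}]
Combine Theorem \ref{Thm:Criterion} with Proposition \ref{Prop:Corot} for part (i), and with Proposition \ref{Prop:Unstable} for part (ii).
\end{proof}

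\end{document}
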